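\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pl}[thm]{Presentation Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheoremstyle{numbered}{7pt}{5pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{numbered}
\newtheorem{para}[thm]{}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sG}{\mathscr{G}}
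\newcommand{\sN}{\mathscr{N}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\newcommand{\stacks}[1]{\cite[Tag~#1]{SP}}

\title{\large\bfseries TORSORS ON SMOOTH ALGEBRAS OVER PR\"UFER RINGS\\ VIA CLASSIFYING SPACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kundu proved the analogue of the Grothendieck--Serre conjecture for totally isotropic reductive group schemes over semilocalisations of smooth algebras over one-dimensional Pr\"ufer rings. We give a short proof that needs neither the isotropy nor the bound on the dimension. We embed the semilocal scheme into an approximation of the space that classifies the forms of the group, and we extend the torsor over this space away from fibrewise codimension two. A rational curve along which the group is constant then joins the given torsor to the trivial one. The only presentation lemma required is a consequence of Zariski's main theorem and holds over any semilocal ring.
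\end{abstract}

\tableofcontents

\section{The Grothendieck--Serre conjecture over Pr\"ufer rings.}

According to a conjecture that goes back to Serre \cite{Ser58} and Grothendieck \cite{Gro58}, the triviality of a torsor under a reductive group scheme over a regular semilocal ring can be tested at the generic points. This article concerns its counterpart for smooth algebras over valuation rings.

\begin{conj}[\v{C}esnavi\v{c}ius, see {\cite[Conjecture~1.1]{Kun25}}]\label{conj}
If a domain $A$ is a semilocalisation of a smooth algebra over a valuation ring and $G$ is a reductive $A$-group scheme, then the map $H^1(A,G)\to H^1(\operatorname{Frac}A,G)$ has trivial kernel.
\end{conj}

\begin{rem}
For noetherian valuation rings this is known. Over a field it is due to Fedorov--Panin \cite{FP15} and Panin \cite{Pan20}. Over a discrete valuation ring, \v{C}esnavi\v{c}ius--Fedorov \cite{CF23} treated totally isotropic groups, and Liu \cite{Liu26} recently treated all reductive groups.
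\end{rem}

We prove the following statement, which contains Conjecture~\ref{conj}.

\begin{thm}\label{thm:main}
Let $R$ be a Pr\"ufer ring, $A$ a semilocalisation of a smooth $R$-algebra, and $G$ a reductive $A$-group scheme. If a $G$-torsor $E$ over $A$ is generically trivial, then it is trivial.
\end{thm}

The main theorem of \cite{Kun25} is the case in which $R$ has Krull dimension one and $G$ is totally isotropic. It extends results of Guo--Liu \cite{GL24} and Kundu \cite{Kun23} on quasi-split groups. For $R$ of any dimension, Guo--Liu \cite{GL23} settled the \emph{constant} case, in which $G$ is defined over $R$, and the case in which $G$ extends to a smooth projective model of $A$.

Our proof quotes two substantial theorems on torsors: the case of semilocal Pr\"ufer domains (Proposition~\ref{prop:prufer}) and sectional invariance over the projective line (Proposition~\ref{prop:sections}). Both are quoted in \cite{Kun25} as well, and, with Dedekind in place of Pr\"ufer, they underlie \cite{CF23} and \cite{Liu26}. What we simplify is the geometry that leads from the first to the second. In \cite{Kun25}, following \cite{CF23}, this consists of two rounds of fibring into curves, equating group schemes on finite \'etale covers, and re-embedding the curves into the affine line. The fibrations come from compactifications, Bertini theorems and weighted blowups, and the argument also calls on Gille's theorem on torsors over opens of the affine line and on a Horrocks principle for isotropic groups. Liu keeps the first round and continues on a relative surface. We use none of these tools.

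The closest precedent for our argument is the treatment of the constant case in \cite{GL23} (see also \cite{PS24}). There, a variant of Lindel's lemma moves the torsor to an open of $\bP^d_R$, and purity extends it away from fibrewise codimension two. A non-constant group has no reason to descend to $\bP^d_R$. Our new step is to replace $\bP^d_R$ by a scheme that carries a versal form of $G$, namely an approximation of a classifying space in the sense of Totaro \cite{Tot99} and Morel--Voevodsky \cite[\S4.2]{MV99}. The torsor is moved to that scheme by the following result.

\begin{pl}\label{pl}
Suppose given
\begin{itemize}
\item[$\circ$] a semilocal ring $B$ and a quotient $A$ of $B$ by an ideal inside the Jacobson radical,
\item[$\circ$] a smooth $B$-algebra $S$ with a $B$-morphism $s\colon S\to A$, and
\item[$\circ$] an $f\in S$ that, for each closed point $x\in\Spec A$, is nonzero in the local ring at $s(x)$ of the $B$-fibre of $\Spec S$.
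\end{itemize}
Let $O$ be the semilocalisation of $B[t]$ at the origins of the closed fibres of $\bA^1_B$. Then there are a flat $O$-algebra $O'$, $B$-morphisms
\[
S\xrightarrow{\ \sigma\ }O'\xrightarrow{\ \epsilon\ }A\qquad\text{with}\qquad \epsilon\circ\sigma=s\quad\text{and}\quad\epsilon(t)=0,
\]
and an element $g\in O$ such that $O/gO\xrightarrow{\sim}O'/gO'$, the element $\sigma(f)$ divides $g$ in $O'$, and $g$ divides in $O$ a monic polynomial of $B[t]$.
\end{pl}

Unlike the presentation lemma of \cite{Kun25}, this statement does not make any subscheme finite over the base. For this reason it has a short local proof, given in \S\ref{sec:pl}, in which finite residue fields need no special care.

\begin{para}[Sketch of the proof of Theorem~\ref{thm:main}]~
\begin{enumerate}[(1)]
\item The group $G$ is the twist of a split group by a torsor under some $H\subset\GL_N$. There is an explicit open $U\subset\bP^n$, with complement of fibrewise codimension two, on which $H$ acts freely. The quotient $M=U/H$ carries a reductive group $\sG$, and $\Spec A$ is a closed subscheme of a semilocalisation of $M_R$ in such a way that $\sG$ restricts to $G$.
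\item By Presentation Lemma~\ref{pl}, the torsor $E$ extends to a generically trivial $\sG$-torsor over an open $W\subset M_R$. By purity, we may take the complement of $W$ to have fibrewise codimension $\geqslant2$.
\item Twisting the quotient map gives a flat $\rho\colon U_A\to M_A$ such that $\rho^*\sG$ is the base change of $G$. The open $\rho^{-1}(W_A)\subset\bP^n_A$ is large enough to receive a map from $\bP^1_A$ through two prescribed sections. This yields a $G$-torsor over $\bP^1_A$ that is $E$ at $0$ and trivial at $\infty$, and sectional invariance applies.
\end{enumerate}
\end{para}

\subsection*{Notations and conventions}
\begin{itemize}
\item[$\circ$] A \emph{Pr\"ufer domain} is a domain whose local rings are valuation rings (fields are allowed). Torsion-free modules over it are flat. A \emph{Pr\"ufer ring} is a finite product of Pr\"ufer domains.
\item[$\circ$] Semilocalisations are taken at finitely many primes.
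\item[$\circ$] Reductive group schemes have connected fibres. Torsors are right torsors, and a torsor is \emph{generically trivial} if it is trivial at every generic point.
\item[$\circ$] We write $\{t=0\}$, $\{t=1\}$ and $\{t=\infty\}$ for the standard sections of the projective line.
\end{itemize}

\section{A presentation lemma over semilocal rings.}\label{sec:pl}

This section proves Presentation Lemma~\ref{pl} and deduces its consequence for torsors, Corollary~\ref{cor:lift}. We keep the notation of the lemma. Let $\fr r$ be the Jacobson radical of $B$, and write $k=B/\fr r=\prod_ik_i$ as a product of fields. The $k_i$ are also the residue fields of $A$ at its maximal ideals.

We first thicken $s$ to a relative curve on whose closed fibres $f$ does not vanish identically.

\begin{lem}\label{lem:curve}
There are an \'etale $B[z]$-algebra $C$ and $B$-morphisms $S\xrightarrow{\sigma}C\xrightarrow{\epsilon}A$, with $\epsilon\circ\sigma=s$ and $\epsilon(z)=0$, such that for every $i$ the element $\sigma(f)$ is nonzero in the local ring $C_i$ of $C\otimes_Bk_i$ at $\fr n_i=\ker(C\to A\to k_i)$.
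\end{lem}

\begin{proof}
The completion of $S\otimes_Bk_i$ at the rational point given by $s$ is a power series ring $k_i[[y_1,\dots,y_d]]$, in which $f$ is nonzero. Let $y^\nu$ be the lexicographically smallest monomial that occurs in $f$, and choose an integer $c>\nu_1+\dots+\nu_d$. After the substitution $y_j\mapsto z^{c^{d-j}}$, every other monomial of $f$ has larger order than $y^\nu$, so $f$ stays nonzero. Thus, for large $r$, we obtain a $B$-morphism $\alpha\colon S\to k[z]/(z^r)$ that agrees with $s$ after mapping to $k$ and such that $\alpha(f)$ is nonzero in each $k_i[z]/(z^r)$.

The pair $(s,\alpha)$ maps $S$ to $A\times_kk[z]/(z^r)$. The map from $B[z]$ to this ring given by $z\mapsto(0,z)$ is surjective; let $J$ be its kernel. By \stacks{07M7}, a section modulo an ideal of a smooth algebra lifts after an \'etale extension that is trivial modulo that ideal. Applied to the smooth $B[z]$-algebra $S[z]$, this gives an \'etale $B[z]$-algebra $C$ with $C/JC=B[z]/J$ and a lift $\sigma\colon S\to C$ of $(s,\alpha)$. Let $\epsilon$ be the projection to $A$. The projection to $k_i[z]/(z^r)$ factors through $C_i$ and does not kill $\sigma(f)$.
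\end{proof}

It remains to correct the coordinate $z$. The use of Zariski's main theorem for this purpose is familiar from Lindel's lemma \cite{Lin81} and from the re-embedding lemmas in \cite[\S2]{CF23}.

\begin{proof}[Proof of Presentation Lemma~\ref{pl}]
Take $C$, $\sigma$ and $\epsilon$ from Lemma~\ref{lem:curve}, and let $O'$ be the semilocalisation of $C$ at the $\fr n_i$. The map $\epsilon$ extends to $O'$. Each $C_i$ is a discrete valuation ring with uniformiser $z$ and residue field $k_i$, in which $h=z^2\sigma(f)$ has a finite valuation $n_i\geqslant2$. So the $\fr n_i$ are isolated points of the closed $B$-fibres of $D=C/hC$. The quasi-finite locus is open, so after inverting an element of $C$ outside the $\fr n_i$ we may assume that $D$ is $B$-quasi-finite and that
\[
D\otimes_Bk=\textstyle\prod_ik_i[z]/(z^{n_i}).
\]
By Zariski's main theorem \stacks{00QB}, $\Spec D$ is open in the spectrum of a finite $B$-algebra $\overline D$. Hence $\overline D\otimes_Bk=(D\otimes_Bk)\times D'$ for some ring $D'$. Lift $(z,1)$ to $\overline u\in\overline D$, and choose $u\in C$ with the same image in $D$ as $\overline u$. Then $u$ lies in every $\fr n_i$, so by subtracting an element of $\fr r$ from both $u$ and $\overline u$ we arrange that $\epsilon(u)=0$.

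View $C$ and $\overline D$ as $B[t]$-algebras via $u$ and $\overline u$. As $n_i\geqslant2$, the element $u$ is a uniformiser of $C_i$, so $du$ generates $\Omega_{C/B}$ at $\fr n_i$ and $B[t]\to C$ is \'etale there. The $\fr n_i$ lie over the maximal ideals of $O$, so $O\to O'$ is faithfully flat.

Now consider the finite $O$-algebra $\overline D\otimes_{B[t]}O$. Since $1-t$ is a unit of $O$, its reduction modulo $\fr r$ is $\prod_ik_i[z]/(z^{n_i})$, with $t$ acting as $z$. Since $\fr rO$ lies in the Jacobson radical of $O$, two things follow. First, this algebra is a quotient of $O$, by Nakayama's lemma. Second, its maximal ideals are the $\fr n_i$, so, being a localisation of $\overline D$, it is the semilocalisation $O'/hO'$. Thus
\[
O/I\xrightarrow{\ \sim\ }O'/hO'\qquad\text{for an ideal } I\subset O.
\]
The ideal $I$ contains a monic polynomial, because $\overline u$ is integral over $B$. Its image in $O\otimes_Bk=\prod_ik_i[t]_{(t)}$ is generated by $(t^{n_i})_i$, which we lift to $g\in I$. Write $g=hv$ in $O'$. The elements $g$ and $h$ have the same finite valuation in each $C_i$, so $v$ is a unit. Therefore $gO'=hO'$, and faithful flatness gives $I=gO$. All the assertions follow.
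\end{proof}

We recall the standard patching statement (\cite[th\'eor\`eme~1.1]{MB96}, see also \cite[Proposition~4.2.1]{Ces22}). If $O\to O'$ is flat and is an isomorphism modulo $g\in O$, then torsors under a smooth affine $O$-group over $O'$ and over $O[\frac1g]$ that are identified over $O'[\frac1g]$ glue to a torsor over $O$.

\begin{cor}\label{cor:lift}
In the setting of Presentation Lemma~\ref{pl}, let $\sG$ be a reductive $B$-group and $\sF$ a $\sG$-torsor over $S$ that is trivial over $S[\frac1f]$. There are a quasi-compact open $W\subset\bA^1_B$ containing $\{t=0\}$ and $\{t=1\}$, and a $\sG$-torsor $\sE$ over $W$ that is trivial on a neighbourhood of $\{t=1\}$ and restricts to $s^*\sF$ on $\Spec A\subset\{t=0\}$.
\end{cor}

\begin{proof}
Let $P\in B[t]$ be a monic polynomial divisible by $g$ in $O$. The torsor $\sigma^*\sF$ is trivial over $O'[\frac1g]$. Patching it with the trivial torsor over $O[\frac1g]$ gives a torsor over $O$ that is trivial over $O[\frac1P]$ and restricts to $s^*\sF$ on $\Spec A$. Spread it out to an affine open $W_0\subset\bA^1_B$ containing $\{t=0\}$, so that it is trivial on $W_0\setminus\{P=0\}$. As $P$ is monic, $\{P=0\}$ is closed in $\bP^1_B$ and misses $\{t=\infty\}$. Glue with the trivial torsor on $\bP^1_B\setminus\{P=0\}$. Finally, pull back along the involution $t\mapsto t/(t-1)$, which fixes $0$ and exchanges $1$ and $\infty$, and restrict to the affine line.
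\end{proof}

\section{Conjecture~\ref{conj} for all reductive groups and all valuation rings.}\label{sec:main}

We shall deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:family}, which places $E$ in a family over $\bP^1_A$. Before proving the latter we collect four preliminaries and construct the scheme $M$. The first preliminary is the quoted case of relative dimension zero, which builds on \cite{Guo24}.

\begin{prop}[{\cite[Appendix~A]{GL23}, \cite[Theorem~5.11]{Kun23}}]\label{prop:prufer}
Over a semilocal Pr\"ufer domain, generically trivial torsors under reductive group schemes are trivial.
\end{prop}

The second is a form of purity. It is due to Guo--Liu \cite[\S2]{GL23}, and its method to Colliot-Th\'el\`ene--Sansuc \cite[th\'eor\`eme~6.13]{CTS79}. We include a direct proof.

\begin{prop}\label{prop:extend}
Let
\begin{itemize}
\item[$\circ$] $X$ be an integral, smooth scheme of finite presentation over a Pr\"ufer domain $R$,
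\item[$\circ$] $\sV$ be a vector bundle on $X$ and $\sG\subset\GL(\sV)$ a smooth closed subgroup with $X$-affine quotient, and
\item[$\circ$] $W\subset X$ be a quasi-compact, $R$-fibrewise dense open.
\end{itemize}
Every generically trivial $\sG$-torsor $\sE$ over $W$ extends to an open $W'\supset W$ whose complement in $X$ is $R$-fibrewise of codimension $\geqslant2$.
\end{prop}

\begin{proof}
Let $K$ be the fraction field of $R$. Only finitely many points $\xi$ of codimension one in $X_K$ lie outside $W$. For such a $\xi$, the scheme $W\cap\Spec\cO_{X,\xi}$ is the generic point of $X$. By a limit argument, $\sE$ is therefore trivial on $W\cap V$ for some affine open $V\ni\xi$, and we glue it with the trivial torsor on $V$. So we may assume that $X_K\setminus W$ has codimension $\geqslant2$ in $X_K$.

\emph{Functions extend.} Let $V=\Spec T$ be a nonempty affine open of $X$, and let $\varphi$ be a function on $V\cap W$. Since $V_K$ is normal and noetherian, $\varphi=a/r$ with $a\in T$ and $0\neq r\in R$. The function $a$ vanishes on $(V\cap W)_{R/rR}$. This open is fibrewise dense in the smooth $R/rR$-scheme $V_{R/rR}$, hence schematically dense \cite[11.10.10]{EGA}. Thus $a\in rT$, and so $\cO(V\cap W)=\cO(V)$.

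\emph{Vector bundles extend.} Let $\sV_\sE$ be the vector bundle on $W$ associated with $\sE$. Extend its dual to a finitely presented $\cO_X$-module \stacks{01PI}, and let $\sN$ be the dual of this extension. Then $\sN|_W=\sV_\sE$. Over an affine open $\Spec T$, dualising a presentation gives an exact sequence
\[
0\to\sN(T)\to T^{\oplus l}\to L\to0\qquad\text{with}\qquad L\subset T^{\oplus l'}.
\]
The modules $L$ and $\sN(T)$ are $R$-torsion-free, hence $R$-flat. As $R$ is a domain, a finite $T$-module that is $R$-flat is finitely presented \cite[premi\`ere partie, th\'eor\`eme~3.4.6]{RG71}. This applies to $L$, so that $\sN(T)$ is finite, and then to $\sN(T)$. By the flatness of $L$, the sequence stays exact on each $R$-fibre. So the restriction of $\sN$ to a fibre is torsion-free, hence free at the points of codimension $\leqslant1$ of that fibre. By the fibrewise criterion of flatness \cite[11.3.10]{EGA}, $\sN$ itself is free at those points. We let $W'$ be the open on which $\sN$ is locally free.

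\emph{The torsor extends.} The torsor $\sE$ is given by a section over $W$ of the $W'$-affine scheme $\Isom(\sV|_{W'},\sN|_{W'})/\sG$. Since functions extend uniquely from $W$ to $W'$, so does this section.
\end{proof}

The third preliminary supplies the rational curve.

\begin{lem}\label{lem:line}
Let $A$ be a semilocal ring, let $n\geqslant2$, and let $Z\subset\bP^n_A$ be a closed subset that is $A$-fibrewise of codimension $\geqslant2$. For disjoint sections $p$ and $q$ of $\bP^n_A\setminus Z$, there is an $A$-morphism $\gamma\colon\bP^1_A\to\bP^n_A\setminus Z$ with $\gamma(0)=p$ and $\gamma(\infty)=q$.
\end{lem}

\begin{proof}
As $A$ is semilocal, we may choose coordinates with $p=[1:0:\dots:0]$ and $q=[0:\dots:0:1]$. If $\gamma_1,\dots,\gamma_n\in tA[t]$ and $\gamma_n$ is monic of larger degree than the others, then $\gamma=[1:\gamma_1:\dots:\gamma_n]$ is a morphism $\bP^1_A\to\bP^n_A$ with the required values. By properness, it avoids $Z$ as soon as its closed fibres do. By the Chinese remainder theorem, we may therefore assume that $A$ is a field $k$, provided that we allow every sufficiently large degree for $\gamma_n$.

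For dimension reasons, some nonzero $F\in k[x_1,\dots,x_{n-1}]$ vanishes on $Z\cap\bA^n_k$. Some form, say of degree $e$, vanishes on $Z$ but not at $q$, so every line parallel to the last axis meets $Z\cap\bA^n_k$ in at most $e$ points. Let $0\neq\theta\in tk[t]$ vanish at the finitely many closed points of $\bA^1_k$ whose residue field has at most $e$ elements. Since $\theta k[t]$ is an infinite subset of a domain, it contains $\gamma_1,\dots,\gamma_{n-1}$ such that $\delta=(\gamma_1,\dots,\gamma_{n-1})$ satisfies $F(\delta)\neq0$.

For each of the finitely many zeros $c\in\bA^1_k$ of $tF(\delta)$, choose $a_c\in\kappa(c)$ with $(\delta(c),a_c)\notin Z$ as follows. If $\theta(c)=0$, take $a_c=0$, which gives the point $p$. Otherwise $\kappa(c)$ has more than $e$ elements, so some $a_c$ works. In every large degree there is a monic $\gamma_n$ with $\gamma_n(c)=a_c$ for all these $c$, and in particular with $\gamma_n(0)=0$. The resulting $\gamma$ avoids $Z$.
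\end{proof}

The fourth is the well-known remedy for the fact that the automorphism group of a reductive group need not be of finite type.

\begin{lem}\label{lem:H}
Let $G$ be a reductive group over a normal domain $A$, and let $G_0$ be the split reductive $\bZ$-group of the same type. Then $G$ is the twist of $G_0$ by a torsor $Q$ under a subgroup $H\subset\Aut(G_0)$ that is an extension of a finite constant group by $G_0^{\mathrm{ad}}$.
\end{lem}

\begin{proof}
By \cite[expos\'e~XXIV, \S1]{SGA3}, the group $\Lambda=\Aut(G_0)/G_0^{\mathrm{ad}}$ is constant, and the $\Lambda$-torsor $T=\Isom(G_0,G)/G_0^{\mathrm{ad}}$ is an \'etale $A$-scheme. Since $A$ is normal, $T$ is a disjoint union of integral opens, one for each point of its generic fibre. These points are finite Galois orbits in a set on which $\Lambda$ acts simply transitively, so $\Lambda$ permutes them transitively with finite stabilisers. Hence a component $T_0$ of $T$ is a torsor under its finite stabiliser $\Gamma\subset\Lambda$. Let $H$ and $Q$ be the preimages of $\Gamma$ and $T_0$.
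\end{proof}

\begin{para}[An approximation of the classifying space]\label{para:M}
Let $G_0$ and $H$ be as in Lemma~\ref{lem:H}. For every large $N$, the smooth affine $\bZ$-group $G_0\rtimes H$ embeds as a closed subgroup of $\GL_N$ \cite[1.4.5]{BT84}. The quotients $\GL_N/G_0$ and $\GL_N/H$ are smooth affine $\bZ$-schemes, because $G_0$ and $H$ are extensions of finite constant groups by reductive groups \cite[Theorems~9.4.1 and 9.7.6]{Alp14}.

Let $\bP^n_\bZ$ have homogeneous coordinates $[Y:z_0:z_1]$, where $Y$ is a matrix of size $(N+1)\times N$, and let $\GL_N$ act by right multiplication on $Y$. The open
\[
U=\{[Y:z_0:z_1]\ :\ \operatorname{rank}Y=N,\ (z_0,z_1)\neq(0,0)\}\subset\bP^n_\bZ
\]
has a complement of fibrewise codimension $2$. The column space of $Y$ and the point $[z_0:z_1]$ define a map $U\to\bP^N\times\bP^1$. This is a $\GL_N$-torsor that is trivial over the standard charts. Over one of them it has the section
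\[
\iota\colon\bA^N\times\bA^1\to U,\qquad\iota(v,t)=\left[\begin{pmatrix}1_N\\v\end{pmatrix}:1:t\right].
\]
Consequently, $M=U/H$ is a Zariski locally trivial bundle over $\bP^N\times\bP^1$ with fibre $\GL_N/H$. It is a smooth $\bZ$-scheme of finite type with geometrically irreducible fibres, and $(v,gH,t)\mapsto\iota(v,t)gH$ is an open immersion
\[
M_0\times\bA^1\hookrightarrow M,\qquad\text{where}\quad M_0=\bA^N\times\GL_N/H.
\]
Twisting $G_0\subset\GL_N$ by the $H$-torsor $U\to M$ gives a reductive $M$-group $\sG\subset\GL(\sV)$ with $M$-affine quotient. Over $M_0\times\bA^1$, this $H$-torsor is the pullback of $Q_0=\bA^N\times\GL_N\to M_0$. So there $\sG$ is the pullback of an $M_0$-group, which we also denote by $\sG$.

Now let $Q$ be an $H$-torsor over a semilocal ring $A$, with associated twist $G$ of $G_0$. We argue as in the theory of versal torsors (compare \cite[Part~I, \S5]{GMS03}). The $\GL_N$-torsor induced by $Q$ is trivial, so $Q$ is the fibre of $\GL_N\to\GL_N/H$ over some $b\in(\GL_N/H)(A)$. Define
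\[
\rho\colon U_A\to M_A,\qquad u\mapsto ub,
\]
by means of the map $U\times\GL_N/H\to M$, $(u,gH)\mapsto ugH$. It has the following properties.
\begin{enumerate}[(a)]
\item\label{rho:flat} It is flat. Indeed, \'etale locally on $A$ it is a translation followed by the quotient map.
\item\label{rho:const} The group $\rho^*\sG$ is the base change of $G$. Indeed, the action map $U_A\times_AQ\to U_A$ is $H$-equivariant and covers $\rho$, so the torsor $U\to M$ pulls back to the base change of $Q$.
\item\label{rho:chart} It sends $\iota(v,t)$ to $(v,b,t)\in M_0\times\bA^1$.
\end{enumerate}
\end{para}

We can now build the family.

\begin{thm}\label{thm:family}
Let $R$, $A$ and $G$ be as in Theorem~\ref{thm:main}, and let $E$ be a generically trivial $G$-torsor over $A$. There is a $G$-torsor over $\bP^1_A$ that restricts to $E$ on $\{t=0\}$ and is trivial on $\{t=\infty\}$.
\end{thm}

\begin{proof}
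Let $A$ be a semilocalisation of the smooth affine $R$-scheme $X$. This scheme is normal and has finitely many irreducible components, so by passing to components we may assume that $R$ and $X$ are integral. By semilocalising $R$ at the images of the closed points of $\Spec A$, we may also assume that the flat map $\Spec A\to\Spec R$ is surjective. Take $G_0$, $H$ and $Q$ from Lemma~\ref{lem:H}.

\emph{Step 1: a divisor away from which $E$ is trivial.} Let $\fr m\subset A$ be a maximal ideal lying over $\fr p\subset R$. The local ring $A_{\fr m}/\fr pA_{\fr m}$ is regular, so the kernel $\fr q$ of $A\to A_{\fr m}/\fr pA_{\fr m}$ is prime; it is a generic point of an $R$-fibre of $X$. \'Etale coordinates show that $A_{\fr q}$ is a local ring of an \'etale algebra over the Gauss valuation ring $R[y_1,\dots,y_d]_{\fr pR[y_1,\dots,y_d]}$. So $A_{\fr q}$ is a valuation ring \stacks{0ASJ}. The semilocalisation of $A$ at the finitely many $\fr q$ is thus a Pr\"ufer domain, and $E$ is trivial over it by Proposition~\ref{prop:prufer}. Hence $E$ is trivial over $A[\frac1f]$ for some $f\in A$ that is nonzero in every $A_{\fr m}/\fr pA_{\fr m}$. We shrink $X$ so that $Q$, $G$, $E$, $f$ and this trivialisation are defined over $X$.

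\emph{Step 2: moving $E$ to $M$.} Carry out the construction of \S\ref{para:M} with $N$ so large that the $R$-algebra $\cO(X)$ has a system of generators $a=(a_1,\dots,a_N)$. We get a point $m=(a,b)\in M_0(A)$ with $m^*Q_0=Q_A$. Let $B$ be the semilocalisation of the affine scheme $(M_0)_R$ at the images under $m$ of the closed points of $\Spec A$. The image of $B\to A$ contains $\cO(X)$, and an element of $B$ that becomes a unit in $A$ is a unit. So $B\to A$ is surjective, with kernel inside the Jacobson radical.

To compare $G$ with $\sG$ we use a scheme of isomorphisms, a device familiar from \cite{OP01}. Put
\[
\Spec S=\Isom_H(\mathrm{pr}_1^*Q,\ \mathrm{pr}_2^*Q_0)\longrightarrow X\times_R\Spec B.
\]
This morphism is smooth and affine, so $S$ is a smooth $B$-algebra. The equality $m^*Q_0=Q_A$ defines a $B$-morphism $s\colon S\to A$. The groups $G$ and $\sG$ are identified over $S$, so $E$ pulls back to a $\sG$-torsor $\sF$ over $S$ that is trivial over $S[\frac1f]$ and satisfies $s^*\sF=E$. For each $\fr m$, the local ring at $s(\fr m)$ of the $B$-fibre of $\Spec S$ is faithfully flat over $A_{\fr m}/\fr pA_{\fr m}$, so $f$ is nonzero in it.

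Apply Corollary~\ref{cor:lift}, and spread out from $B$ to an open of $(M_0)_R$. We obtain a quasi-compact open $W\subset(M_0\times\bA^1)_R\subset M_R$ containing the $A$-points $(m,0)$ and $(m,1)$, and a generically trivial $\sG$-torsor $\sE$ over $W$ such that
\[
(m,0)^*\sE\cong E\qquad\text{and}\qquad(m,1)^*\sE\ \text{is trivial}.
\]
Since $\Spec A\to\Spec R$ is surjective, $W$ meets every $R$-fibre of $M_R$. These fibres are irreducible, so $W$ is fibrewise dense. By Proposition~\ref{prop:extend}, we may enlarge $W$ and assume that $M_R\setminus W$ is $R$-fibrewise of codimension $\geqslant2$.

\emph{Step 3: the rational curve.} By \S\ref{para:M}(\ref{rho:flat}), the complement of $\rho^{-1}(W_A)$ in $U_A$, and hence also in $\bP^n_A$, is $A$-fibrewise of codimension $\geqslant2$. By (\ref{rho:const}), the pullback $\rho^*\sE$ is a $G$-torsor over $\rho^{-1}(W_A)$. By (\ref{rho:chart}), this open contains the disjoint sections $p=\iota(a,0)$ and $q=\iota(a,1)$, and $\rho^*\sE$ restricts to $E$ on $p$ and is trivial on $q$. The pullback of $\rho^*\sE$ along the morphism $\gamma\colon\bP^1_A\to\rho^{-1}(W_A)$ of Lemma~\ref{lem:line} is the required torsor.
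\end{proof}

The last ingredient is the second quoted theorem. It is due to Panin--Stavrova \cite{PS25} and, in this generality, to \v{C}esnavi\v{c}ius--Fedorov.

\begin{prop}[{\cite[Theorem~3.5]{CF23}, numbered 3.6 in the version cited in \cite{Kun25}}]\label{prop:sections}
Let $G$ be a reductive group scheme over a semilocal ring $A$. The pullbacks of a $G$-torsor over $\bP^1_A$ along any two sections in $\bP^1_A(A)$ are isomorphic.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:sections} to the torsor of Theorem~\ref{thm:family} and the sections $\{t=0\}$ and $\{t=\infty\}$.
\end{proof}

\end{document}
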